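\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Kn}{K_{\mathrm{num}}}

\begin{document}

\title[Derived categories of moduli spaces]{Derived categories of moduli spaces and Fourier--Mukai partners: elliptic surfaces}
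\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elliptic surfaces, moduli of sheaves, D-equivalence conjecture, Hilbert schemes}
\subjclass[2020]{Primary 14F08, 14J27; Secondary 14D20, 14E30}

\begin{abstract}
On a relatively minimal complex elliptic surface, we prove that the moduli spaces of stable sheaves of coprime rank and fiber degree, for polarizations close to the fiber class, are derived equivalent to products of a Picard variety and a Hilbert scheme of points. Arbitrary singular and multiple fibers are allowed. As an application, we find all Fourier--Mukai partners of the Hilbert scheme of $n\geq 2$ points on a Weierstra\ss\ surface of Kodaira dimension one over $\PP^1$. They are exactly its smooth minimal models, and there are $\frac12\sum_{q\leq n}\varphi(q)$ of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Friedman's work on Donaldson invariants \cite{Fr}, sheaves on an elliptic surface have been studied through polarizations close to the fiber class. For such a polarization, a torsion-free sheaf of coprime rank and fiber degree is stable exactly when its restriction to a general fiber is stable. Bridgeland \cite{Br98} and Yoshioka \cite{Yo99} showed that the resulting moduli spaces are birational to products of a Picard variety and a Hilbert scheme of points. Bridgeland's map is induced by an equivalence between the derived categories of two surfaces. It need not be an isomorphism, because the equivalence does not take every stable sheaf to a stable sheaf. We show that this failure is invisible to the derived categories of the moduli spaces themselves.

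\subsection{From a birational map to an equivalence}
Let $\pi\colon X\to C$ be a relatively minimal elliptic surface, with general fiber $f$. Let $v$ be a numerical class of rank $r>0$ and fiber degree $d=c_1(v)\cdot f$, with $\gcd(r,d)=1$. Write $M_X(v)$ for the moduli space just described, and put
\[
n=n(v)=\tfrac12\big(\chi(\OO_X)-\chi(v,v)\big).
\]
By \cite[Theorem 1.1]{Br98}, every connected component $M$ of $M_X(v)$ is a smooth projective variety birational to $\Pic^0(Y)\times Y^{[n]}$, where $Y$ is a moduli space of sheaves on the fibers of $\pi$.

\begin{prob}\label{prob:one}
Are $M$ and $\Pic^0(Y)\times Y^{[n]}$ derived equivalent?
\end{prob}

A positive answer produces Fourier--Mukai partners of Hilbert schemes, and so leads to a second question.

\begin{prob}\label{prob:two}
Which smooth projective varieties are derived equivalent to $X^{[n]}$?
\end{prob}

\subsection{Relations to other problems}
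Both problems are instances of general questions on derived categories.

\textbf{The D-equivalence conjecture.} Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw} conjecture that $K$-equivalent smooth projective varieties are derived equivalent. This applies to any two birational smooth minimal models, and so predicts a positive answer to Problem \ref{prob:one} when $K_X$ is nef. The conjecture holds in dimension three \cite{Br02}. Halpern-Leistner \cite{HL} proved it for moduli spaces of sheaves on K3 surfaces, which settles Problem \ref{prob:one} when $X$ is K3, and Maulik, Shen, Yin and Zhang \cite{MSYZ} extended this to all varieties of $K3^{[n]}$-type. These last two results concern holomorphic symplectic varieties. By contrast, if $X$ has Kodaira dimension one, then $M$ has Kodaira dimension $n$.

\textbf{Fourier--Mukai partners.} The partners of an elliptic surface were determined by Bridgeland and Maciocia \cite{BM01}, and Toda \cite{To06} studied those of varieties whose Iitaka fibers are curves. For Hilbert schemes, Ploog \cite{Pl} deduced from the McKay correspondence \cite{BKR,Hai} that an equivalence between surfaces induces one between their Hilbert schemes. If $X$ has a section and Kodaira dimension one, then $X$ is its own only partner, so this construction gives no new partners of $X^{[n]}$. We will see that their number nevertheless grows quadratically in $n$.

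\subsection{Main results and applications}
Our first theorem solves Problem \ref{prob:one} for every $X$.

\begin{thm}\label{thm:main1}
Let $X$ be a relatively minimal complex elliptic surface. Let $v$ be a class of positive rank, coprime to its fiber degree, with $n=n(v)\geq0$. Then $M_X(v)$ is nonempty, and each of its connected components $M$ satisfies
\[
D^b(M)\simeq D^b\big(\Pic^0(Y)\times Y^{[n]}\big).
\]
If $H^1(X,\OO_X)=0$, then $D^b(M)\simeq D^b(X^{[n]})$.
\end{thm}

Thus on a regular surface $D^b(M)$ depends only on the dimension of $M$. For example, if $X$ is rational then $M$ has a full exceptional collection (Corollary \ref{cor:rational}). Our second theorem solves Problem \ref{prob:two} for Weierstra\ss\ surfaces of Kodaira dimension one over $\PP^1$.

\begin{thm}\label{thm:main2}
Let $X\to\PP^1$ be an elliptic surface with a section, with integral fibers, and with $\chi(\OO_X)\geq3$. Let $n\geq 2$. For a smooth projective variety $Z$, the following are equivalent:
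\begin{itemize}
\item[(i)] $D^b(Z)\simeq D^b(X^{[n]})$;
\item[(ii)] $Z$ is birational to $X^{[n]}$ and $K_Z$ is nef;
\item[(iii)] $Z\cong M_X(v)$ for a class $v$ as in Theorem \ref{thm:main1} with $n(v)=n$.
\end{itemize}
Up to isomorphism there are exactly $\frac12\sum_{q=1}^n\varphi(q)$ such varieties, where $\varphi$ is Euler's function.
\end{thm}

Condition (ii) says that $Z$ is $K$-equivalent to $X^{[n]}$. So the D-equivalence conjecture holds for this birational class, together with its converse and with the finiteness of Fourier--Mukai partners conjectured in \cite{Kaw}. For $n=2,\dots,7$ the numbers of partners, counting $X^{[n]}$ itself, are $1,2,3,5,6,9$.

The argument has four steps.
\begin{itemize}
\item[\textbf{Step 1.}] Following Yoshioka \cite{Yo24}, we place $M_X(v)$ in a family of moduli spaces $M_s$, where the parameter $s$ bounds the slopes of subsheaves and quotients supported on fibers. We show that the stack at each wall has a good moduli space.
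\item[\textbf{Step 2.}] Only sheaves supported on fibers split off at a wall, and $K_X$ has degree zero on them. This makes the Ext-quiver of the corresponding sheaves on the total space of $\omega_X$ symmetric, even near multiple fibers. We also show that a Higgs field never makes an unstable sheaf semistable. Toda's window theorem \cite{To24} then shows that $D^b(M_s)$ does not depend on $s$.
\item[\textbf{Step 3.}] A relative Fourier--Mukai transform turns stability on either side of a suitable wall into ordinary stability on $Y$. On one side the transform has to be followed by the derived dual. Choosing the wall so that the transformed rank is one gives Theorem \ref{thm:main1}.
\item[\textbf{Step 4.}] For $X^{[n]}$ the walls are Farey fractions, and Step 3 describes the contraction at each of them. This lists the smooth minimal models. A monodromy argument on the fibers of the canonical map shows that there are no further partners.
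\end{itemize}

Section \ref{sec:prelim} fixes notation and states the results that we quote. Sections \ref{sec:stab}, \ref{sec:wall} and \ref{sec:FM} carry out Steps 1, 2 and 3. In Section \ref{sec:models} we classify the smooth minimal models of $X^{[n]}$, and in Section \ref{sec:partners} we prove Theorem \ref{thm:main2}. The numerical computations are collected in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We work over $\CC$. We write $D^b$ for the bounded derived category of coherent sheaves, $\Kn$ for the numerical Grothendieck group, and $E^\vee=R\mathcal{H}om(E,\OO)$. The subscript $0$ on a Hom or Ext group denotes the trace-free part.

We will use the following criterion \cite[Proposition 5.4]{BM02}. If $G$ is a complex on a smooth projective variety and $\Hom(G,\OO_y[i])=0$ for all points $y$ and all $i\notin\{p,p+1\}$, then $G$ is isomorphic to a complex of vector bundles in degrees $-p-1,-p$. Also, on a smooth surface, a map of vector bundles that is injective on fibers outside a finite set has torsion-free cokernel.

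\subsection{Fiber sheaves}
Throughout, $\pi\colon X\to C$ is a relatively minimal genus one fibration on a smooth projective surface. The class $K_X$ is numerically a rational multiple of $f$. We call $X$ a \emph{Weierstra\ss\ surface} if $\pi$ has a section and integral fibers.

We write $r(E)$ for the rank and $d(E)=c_1(E)\cdot f$. A \emph{fiber sheaf} is a coherent sheaf supported on finitely many fibers, or equivalently one with $r=d=0$. Given an ample class $H$, a nonzero fiber sheaf $F$ has degree and slope
\[
e(F)=H\cdot c_1(F),\qquad \mu(F)=\chi(F)/e(F),
\]
with $\mu(F)=+\infty$ if $F$ is zero-dimensional. Stability of fiber sheaves refers to $\mu$, and skyscraper sheaves count as stable. Tensoring with $\omega_X$ preserves $\mu$ and stability.

\subsection{Moduli spaces}
A coherent sheaf is \emph{generically stable} if its restriction to a general fiber is a stable vector bundle. This condition is open in flat families. The torsion subsheaf of such a sheaf is a fiber sheaf.

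\begin{lem}\label{lem:nonneg}
If $E$ is torsion-free and generically stable, then $n(E)\geq0$.
\end{lem}

\begin{proof}
A trace-free map $E\to E$ or $E\to E\otimes\omega_X$ vanishes on a general fiber, hence vanishes. By Serre duality $\Hom(E,E)_0=\Ext^2(E,E)_0=0$, so $2n(E)=\ext^1(E,E)_0$.
\end{proof}

Let $v\in\Kn(X)$ have positive rank coprime to its fiber degree. For polarizations close enough to $f$, the slope semistable torsion-free sheaves of class $v$ are slope stable, and they are exactly the generically stable torsion-free sheaves of class $v$ \cite[Proposition 7.1]{Br98}. They form a fine, smooth, projective moduli space $M_X(v)$ of pure dimension $2n(v)+h^1(\OO_X)$.

\subsection{Relative Fourier--Mukai transforms}\label{para:FM}
Let $a>0$ and $b$ be integers with $\gcd(a\,H\cdot f,b)=1$. By \cite[Sections 4--6]{Br98}, there is a relatively minimal elliptic surface $Y=J_X(a,b)$ over $C$ parametrizing pairwise non-isomorphic stable fiber sheaves $P_y$ with $c_1(P_y)\equiv af$ and $\chi(P_y)=b$. The universal sheaf on $Y\times_CX$ defines an equivalence. We shift it so that
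\[
\Phi\colon D^b(Y)\xrightarrow{\ \sim\ }D^b(X),\qquad \Phi(\OO_y)=P_y[1].
\]
In particular $P_y\otimes\omega_X\cong P_y$. The functor $\Phi$ restricts to an equivalence on general fibers, where it exchanges stable sheaves up to shift, and it acts on $(r,d)$ through $\mathrm{SL}_2(\mathbb{Z})$. The surfaces $X$ and $Y$ have the same $\chi(\OO)$ and $h^1(\OO)$. Up to isomorphism, $Y$ depends only on $\pm b$ modulo the least positive fiber degree of a divisor on $X$ \cite[Section 4]{BM01}.

\subsection{The Uhlenbeck contraction}\label{para:Uhl}
Suppose $X$ is simply connected. Let $w$ have rank $q\geq2$ coprime to its fiber degree, and put $n=n(w)$. There is a morphism $\gamma$ from $M_X(w)$ to a projective scheme that identifies two sheaves exactly when they have the same double dual and the same cycle of singularities \cite[Section 8.2]{HuL}.

If $E^{**}/E$ has length $\ell>0$, then $n(E^{**})=n-q\ell$ by \eqref{eq:A2}, so $\ell\leq n/q$. The scheme of length $\ell$ quotients of a rank $q$ bundle has dimension $\ell(q+1)$, and the quotients supported at a given point form a subscheme of dimension $q\ell-1$ \cite{EL}. Therefore the sheaves with a given $\ell$ form a locus of codimension at least $\ell(q-1)$, on which the fibers of $\gamma$ have dimension at most $q\ell-1$. In particular the locally free sheaves are dense.

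A \emph{Hecke line} is the family of kernels of a pencil of surjections $V\to\OO_x$, with $V$ and $x$ fixed. If $M_X(w+[\OO_x])$ is nonempty, then the exceptional locus of $\gamma$ has codimension exactly $q-1$, and its stratum $\ell=1$ is covered by Hecke lines. In rank one, we let $\gamma$ be the Hilbert--Chow morphism. Hecke lines cover a dense subset of its exceptional divisor, and it has fibers of dimension $n-1$.

\subsection{The window theorem}\label{para:window}
Let $\Xf$ be a quasi-smooth derived stack with tangent complex $\TT$. Assume that its classical truncation is of finite type, has affine diagonal, and admits a good moduli space. Let
\[
\Nc=\operatorname{Spec}\operatorname{Sym}\mathcal{H}^1(\TT)
\]
be the classical truncation of its $(-1)$-shifted cotangent stack. Given a line bundle $L$ on $\Xf$, a point of $\Nc$ is \emph{$L$-semistable} if $L$ has weight $\leq0$ at the origin for every map $[\mathbb{A}^1/\mathbb{G}_m]\to\Nc$ sending $1$ to that point. Toda defines $\mathcal{DT}(\Xf,L)$ as the quotient of $D^b(\Xf)$ by the objects whose singular support lies in the $L$-unstable locus. If the semistable locus is the preimage of an open substack $\mathfrak U\subset\Xf$, these are the objects supported off $\mathfrak U$, and so $\mathcal{DT}(\Xf,L)=D^b(\mathfrak U)$.

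\begin{thm}[{Toda \cite[Chapter 6]{To24}}]\label{thm:window}
Suppose that at every closed point $x\in\Xf$ the stabilizer $G_x$ is connected, and that the $G_x$-representation $\mathbb{S}_x=H^0(\TT|_x)\oplus H^1(\TT|_x)^*$ satisfies the following conditions.
\begin{itemize}
\item[(a)] It is isomorphic to its dual.
\item[(b)] Its weights span the real character space of a maximal torus of $G_x$.
\item[(c)] The character $L|_x$ lies in no proper subspace spanned by weights of $\mathbb{S}_x$ and roots of $G_x$.
\end{itemize}
Then $\mathcal{DT}(\Xf,L)\simeq\mathcal{DT}(\Xf,L^{-1})$.
\end{thm}

\begin{rem}
This is the symmetric case of Toda's theorem, which builds on \cite{SVdB,HLS,HL}. In his terms, (a) gives a symmetric structure with no complementary summand, and (b), (c) make $L^{\pm1}$ generic for it. Both categories are then equivalent to one window subcategory of $D^b(\Xf)$.

Toda also assumes that the formal fiber of the good moduli map at $x$ is the quotient by $G_x$ of the zero locus of an equivariant map from $H^0(\TT|_x)$ to $H^1(\TT|_x)$. This is automatic here. The slice theorem \cite{AHR} embeds a slice equivariantly in the formal fiber of its tangent space. The minimal generators of its ideal form a quotient of $H^1(\TT|_x)^*$, and they lift equivariantly because $G_x$ is reductive.
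\end{rem}

\section{Stability along the fibers}\label{sec:stab}

Until the end of Section \ref{sec:FM}, we fix $v$ of rank $r>0$ and fiber degree $d$, with $\gcd(r,d)=1$ and $n=n(v)\geq0$. After tensoring with a line bundle we may assume that $H=c_1(v)$ is ample, and we use this class to define slopes. For a fiber sheaf $F$, put
\[
\rho(F)=e(F)-r\chi(F).
\]
Thus $\rho(F)>0$ if and only if $F\neq0$ and $\mu(F)<1/r$. By \eqref{eq:A1} and \eqref{eq:A2},
\begin{equation}\label{eq:rho}
\chi(v,F)=\chi(F,v)=-\rho(F),\qquad n(v-[F])\leq n-\rho(F).
\end{equation}

\begin{defn}
Let $s<1/r$ be rational. A generically stable sheaf $E$ of class $v$ is \emph{$s$-semistable} if all its nonzero fiber subsheaves have slope $\leq s$, and all its nonzero fiber quotients have slope $\geq s$.
\end{defn}

This is a form of the stability used in \cite{Yo24}. Notice that $E$ may have torsion. We prove what we need directly.

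\begin{lem}\label{lem:bound}
Let $E$ be generically stable of class $v$, with torsion subsheaf $T$. Assume that all nonzero subsheaves of $T$ have slope $<1/r$. Then $\rho(T)\leq n$. Moreover, $1\leq\rho(F)\leq n$ if $F$ is the first Harder--Narasimhan factor of $T\neq0$, or a fiber quotient of $E$ of slope $<1/r$.
\end{lem}

\begin{proof}
Let $E\to Q$ be a fiber quotient, possibly zero. Let $E'$ be its kernel, and let $T'\subset T$ be the torsion subsheaf of $E'$. Then $E'/T'$ is torsion-free and generically stable of class $v-[Q\oplus T']$. Lemma \ref{lem:nonneg} and \eqref{eq:rho} give $\rho(Q)+\rho(T')\leq n$. As $\rho(T')\geq0$, we get $\rho(Q)\leq n$. Taking $Q=0$ gives $\rho(T)\leq n$. Finally, $\rho$ is additive, and it is positive on every Harder--Narasimhan factor of $T$.
\end{proof}

The slopes of the sheaves $F$ in the lemma belong to the set of \emph{walls}
\[
\Sigma=\Big\{\frac1r-\frac{\rho}{re}\ :\ \rho,e\in\mathbb{Z},\ 1\leq\rho\leq n,\ e\geq1\Big\}.
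\]
Only finitely many walls lie below any given $s<1/r$. From now on, $\epsilon$ denotes a sufficiently small positive rational number.

\begin{prop}\label{prop:moduli}
Let $s<1/r$ be rational.
\begin{itemize}
\item[(a)] Semistability is constant on each interval of $(-\infty,1/r)\setminus\Sigma$. For $s\ll0$, the $s$-semistable sheaves are the points of $M_X(v)$.
\item[(b)] A sheaf is $(s-\epsilon)$-semistable if and only if it is $s$-semistable with no fiber subsheaf of slope $s$. It is $(s+\epsilon)$-semistable if and only if it is $s$-semistable with no fiber quotient of slope $s$.
\item[(c)] The $s$-semistable sheaves form an open substack of finite type in the stack of coherent sheaves, and it admits a good moduli space.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem:bound}, the parameters for which a given sheaf is semistable form an interval that is closed in $(-\infty,1/r)$, with endpoints in $\Sigma\cup\{-\infty,1/r\}$. This interval is unbounded below exactly when the sheaf is torsion-free. This proves (a) and (b).

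For openness, consider a flat family of generically stable sheaves $E_t$ of class $v$ over a base of finite type. Their torsion subsheaves form a bounded set. So $e(F)$ is bounded for fiber subsheaves $F\subset E_t$, and $\chi(F)\leq h^0(E_t)$ is bounded above. The subsheaves with $\mu(F)>s$ therefore have finitely many numerical classes. Since relative Quot schemes are proper, the locus where no such subsheaf exists is open. On this locus Lemma \ref{lem:bound} applies, and a fiber quotient $Q$ with $\mu(Q)<s$ satisfies
\[
0<(1-rs)\,e(Q)<\rho(Q)\leq n.
\]
These quotients also have finitely many classes, and openness follows in the same way.

If $E$ is $s$-semistable with torsion subsheaf $T$, then $(1-rs)e(T)\leq\rho(T)\leq n$. Thus $T$ is a pure sheaf of maximal slope $\leq s$ in one of finitely many classes, and so lies in a bounded set \cite[Theorem 3.3.7]{HuL}. Since $E/T\in M_X(v-[T])$, the sheaves $E$ are bounded as well.

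Finally, put $\theta(G)=\chi(G)-sH\cdot c_1(G)$, and consider the additive function
\[
p(G)=\Big(r\,d(G)-d\,r(G),\ \theta(G)-\frac{r(G)}{r}\theta(v)\Big)\in\QQ^2,
\]
where $\QQ^2$ is ordered lexicographically. We claim that a sheaf $E$ of class $v$ is $s$-semistable if and only if $p(G)\leq0=p(v)$ for all $G\subset E$. The inequality for the first coordinate says that $E$ is generically stable. If the first coordinate vanishes then, by coprimality, either $G$ or $E/G$ is a fiber sheaf, and the second coordinate is $\theta(G)$ or $-\theta(E/G)$ respectively. This proves the claim. By \cite[Theorem 7.23]{AHLH}, the semistable locus of an additive function with values in a totally ordered group has a good moduli space whenever it is open and quasi-compact.
\end{proof}

\begin{lem}\label{lem:JH}
Let $E$ be $s$-semistable.
\begin{itemize}
\item[(a)] There is a largest fiber subsheaf $F\subset E$ of slope $s$, and a fiber quotient $E\to Q$ of slope $s$ whose kernel has no fiber quotient of slope $\leq s$. Here $F$ and $Q$ may be zero, and otherwise they are semistable.
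\item[(b)] The sheaf $E$ has a finite filtration with associated graded sheaf
\begin{equation}\label{eq:poly}
F_0\oplus F_1^{\oplus m_1}\oplus\dots\oplus F_k^{\oplus m_k},
\end{equation}
where $F_1,\dots,F_k$ are distinct stable fiber sheaves of slope $s$, and $F_0$ is generically stable with no fiber subsheaf of slope $\geq s$ and no fiber quotient of slope $\leq s$.
\end{itemize}
In particular, every closed point of the stack of $s$-semistable sheaves has the form \eqref{eq:poly}.
\end{lem}

\begin{proof}
Let $F$ be the first Harder--Narasimhan factor of the torsion if it has slope $s$, and let $F=0$ otherwise. By Lemma \ref{lem:bound}, the degrees of the fiber quotients of slope $s$ are bounded. Take $Q$ of maximal degree. It is semistable because all its quotients have slope $\geq s$. A fiber quotient of the kernel with slope $\leq s$ would give a fiber quotient of $E$ with slope $\leq s$ and larger degree, which is impossible. This proves (a).

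For (b), apply the construction of $Q$ to $E/F$, let $F_0$ be the kernel, and refine by Jordan--H\"older filtrations. The sheaf \eqref{eq:poly} is $s$-semistable and is a degeneration of $E$, which gives the last statement.
\end{proof}

\section{Crossing a wall}\label{sec:wall}

We first remove the scalar automorphisms and the trace part of the obstructions. Choose $a>0$ and $b$ with $ad-br=1$, and a bundle $P$ of rank $a$ and degree $b$ on a smooth fiber. Then $\chi(P,v)=-1$, while $\chi(P,F)=0$ for every fiber sheaf $F$. On the stack of sheaves of class $v$, consider the line bundles with fibers
\[
N|_E=\det R\Hom(P,E)^{-1},\qquad L|_E=\det R\Gamma(E)\otimes\det R\Gamma(E(-H))^{-1}.
\]

Take the derived stack of $s$-semistable sheaves. Form its fiber product with the classical Picard stack over the derived Picard stack, along the determinant map of \cite{STV}. Let $\Xf_s$ be the $\mathbb{G}_m$-torsor of trivializations of $N$ over the result. Scalars act on $N$ with weight one. So the stack of Proposition \ref{prop:moduli} is the product of $B\mathbb{G}_m$ with the truncation of $\Xf_s$, and the latter has a good moduli space. The derivative of the determinant is the trace, so
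\[
\TT|_E\cong R\Hom(E,E)_0[1]\oplus H^1(X,\OO_X).
\]
Hence $\Xf_s$ is quasi-smooth. By Serre duality, the stack $\Nc$ of Section \ref{para:window} parametrizes points $E$ of $\Xf_s$ together with a \emph{Higgs field} $\phi\in\Hom(E,E\otimes\omega_X)_0$.

\begin{lem}
If $s\notin\Sigma$, then $\Xf_s$ is a smooth algebraic space.
\end{lem}

\begin{proof}
The image of a trace-free map $E\to E$ or $E\to E\otimes\omega_X$ is a fiber sheaf. If nonzero, it has slope $\geq s$ as a quotient and $\leq s$ as a subsheaf. Lemma \ref{lem:bound} then gives $s\in\Sigma$. So there are no automorphisms and no obstructions.
\end{proof}

For $s\notin\Sigma$ we write $M_s=\Xf_s$. Now let $s$ be a wall. By Proposition \ref{prop:moduli}, the spaces $M_{s-\epsilon}$ and $M_{s+\epsilon}$ are open substacks of $\Xf_s$.

\begin{prop}\label{prop:symmetric}
The pair $(\Xf_s,L)$ satisfies the hypotheses of Theorem \ref{thm:window}.
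\end{prop}

\begin{proof}
Write a closed point as $E=\bigoplus_{i=0}^kF_i\otimes U_i$, as in \eqref{eq:poly}, with $U_0=\CC$. By Lemma \ref{lem:JH}, we have $\Hom(F_i,F_j)=0$ for $i\neq j$, and each $F_i$ is simple. So $\operatorname{Aut}(E)=\mathbb{G}_m\times\prod_{i\geq1}\mathrm{GL}(U_i)$. This group acts on $N|_E$ through its first factor, and therefore
\[
G_E=\prod_{i\geq1}\mathrm{GL}(U_i),
\]
which is connected. Up to trivial summands,
\[
\mathbb{S}_E=\bigoplus_{i,j\geq0}\Hom(U_i,U_j)^{\oplus a_{ij}},\qquad a_{ij}=\ext^1(F_i,F_j)+\ext^2(F_j,F_i).
\]
If $i\neq j$, then one of $F_i,F_j$ is a fiber sheaf, and \eqref{eq:A1} gives
\[
a_{ij}-a_{ji}=\chi(F_j,F_i)-\chi(F_i,F_j)=0.
\]
This proves (a).

We claim that the graph on $\{0,\dots,k\}$ that joins $i$ to $j$ when $a_{ij}>0$ is connected. Otherwise, let $I$ be a component not containing $0$, and put $F=\bigoplus_{i\in I}F_i\otimes U_i$. For $i\in I$ and $j\notin I$, the vanishing of $a_{ij}$ and $a_{ji}$ gives $\chi(F_j,F_i)=0$. Hence
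\[
-\rho(F)=\chi(E,F)=\chi(F,F)=-c_1(F)^2\geq0.
\]
But $F$ has slope $s<1/r$, so $\rho(F)>0$. This proves the claim.

Let $\varepsilon_1,\dots,\varepsilon_t$ be the weights of $\bigoplus_{i\geq1}U_i$, and put $\varepsilon_0=0$. Every weight of $\mathbb{S}_E$ and every root of $G_E$ has the form $\varepsilon_\alpha-\varepsilon_\beta$. A set of such vectors spans the character space if and only if the corresponding graph on $\{0,\dots,t\}$ is connected. So the claim proves (b).

If a set of such vectors does not span, choose a component of its graph that does not contain $0$. The sum of the coordinates indexed by this component vanishes on the set. On the other hand, $L|_E=\prod_{i\geq1}(\det U_i)^{e(F_i)}$ has all its coordinates positive. This proves (c).
\end{proof}

\begin{prop}\label{prop:Higgs}
The $L$-semistable and $L^{-1}$-semistable loci in $\Nc$ are the preimages of $M_{s-\epsilon}$ and $M_{s+\epsilon}$, respectively.
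\end{prop}

\begin{proof}
A map $[\mathbb{A}^1/\mathbb{G}_m]\to\Nc$ through $(E,\phi)$ is a finite decreasing filtration $E^{\geq w}$ preserved by $\phi$, such that $\operatorname{gr}E$ is $s$-semistable and $N$ has weight zero on it. As $\operatorname{gr}E$ is generically stable, exactly one graded piece has positive rank, and the condition on $N$ says that this piece is $\operatorname{gr}^0E$. The other nonzero pieces are fiber sheaves. They have slope $s$, being summands of an $s$-semistable sheaf. With the convention that $\operatorname{gr}^wE$ has weight $w$, the weight of $L$ is
\[
\sum_{w\neq0}w\,e(\operatorname{gr}^wE).
\]

If $E\in M_{s-\epsilon}$, then $E^{\geq1}=0$ by Proposition \ref{prop:moduli}(b). So the weight is $\leq0$, and $(E,\phi)$ is $L$-semistable. If $E\notin M_{s-\epsilon}$, then the subsheaf $F$ of Lemma \ref{lem:JH}(a) is nonzero. Its image $\phi(F)$ is zero or has slope $\geq s$, and hence lies in $F\otimes\omega_X$. Placing $F$ in weight $1$ gives a filtration that is preserved by $\phi$ and destabilizes $(E,\phi)$.

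Similarly, if $E\in M_{s+\epsilon}$, then $E^{\geq0}=E$, and $(E,\phi)$ is $L^{-1}$-semistable. Otherwise the quotient $Q=E/E'$ of Lemma \ref{lem:JH}(a) is nonzero. Consider the composition
\[
E'\longrightarrow E\xrightarrow{\ \phi\ }E\otimes\omega_X\longrightarrow Q\otimes\omega_X.
\]
A nonzero image would be a fiber quotient of $E'$ of slope $\leq s$, so the composition vanishes. Thus $\phi$ preserves $E'$, and placing $Q$ in weight $-1$ destabilizes $(E,\phi)$ for $L^{-1}$.
\end{proof}

\begin{thm}\label{thm:wallcross}
For every rational $s<1/r$ outside $\Sigma$, we have $D^b(M_s)\simeq D^b(M_X(v))$.
\end{thm}

\begin{proof}
At a wall $s'$, Proposition \ref{prop:Higgs} identifies $\mathcal{DT}(\Xf_{s'},L^{\pm1})$ with $D^b(M_{s'\mp\epsilon})$. These two categories are equivalent by Proposition \ref{prop:symmetric} and Theorem \ref{thm:window}. There are finitely many walls below $s$, so we conclude by Proposition \ref{prop:moduli}(a).
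\end{proof}

\begin{rem}
The argument of \cite{HL} for K3 surfaces uses a self-dual cotangent complex. On a multiple fiber, tensoring with $\omega_X$ can move the sheaves $F_i$, and $\Ext^1(E,E)$ need not be a self-dual representation. This is why we work with $\mathbb{S}_E$ and with Higgs fields, as Toda does for one-dimensional sheaves in \cite{To24}.
\end{rem}

\section{Preserving stability under the relative transform}\label{sec:FM}

Let $a>0$ and $b$ satisfy $\gcd(ad,b)=1$ and $q:=ad-br>0$. Let $Y$ and $\Phi$ be as in Section \ref{para:FM}, and put
\[
s=\mu(P_y)=\frac{b}{ad}<\frac1r,\qquad w=\Phi^{-1}(v).
\]
For every complex $E$ on $X$ we have
\begin{equation}\label{eq:fibers}
\Hom(\Phi^{-1}E,\OO_y[i])=\Ext^{i+1}(E,P_y),\qquad \Ext^2(E,P_y)=\Hom(P_y,E)^*.
\end{equation}
So $w$ has rank $-\chi(v,P_y)=q$. This rank is coprime to the fiber degree of $w$, and $n(w)=n$.

\begin{lem}\label{lem:WIT}
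Let $F$ be a stable fiber sheaf on $X$. If $\mu(F)>s$, then $\Phi^{-1}F$ is a fiber sheaf. If $\mu(F)\leq s$, then $\Phi^{-1}F[1]$ is a fiber sheaf.
\end{lem}

\begin{proof}
The complex $\Phi^{-1}F$ is supported on a fiber. If $\mu(F)>s$, then $\Hom(F,P_y)=0$ for all $y$. By \eqref{eq:fibers}, $\Phi^{-1}F$ is then a complex of vector bundles in degrees $-1,0$. Its differential is generically injective, hence injective.

Suppose that $\mu(F)\leq s$. If $F\cong P_y$, then $\Phi^{-1}F[1]=\OO_y$. Otherwise $\Hom(P_y,F)=0$ for all $y$, and the same argument applies in degrees $0,1$.
\end{proof}

\begin{prop}\label{prop:FM}
The assignments $E\mapsto\Phi^{-1}E$ and $E\mapsto(\Phi^{-1}E)^\vee$ define isomorphisms
\[
M_{s+\epsilon}\cong M_Y(w),\qquad M_{s-\epsilon}\cong M_Y(w^\vee).
\]
Under either of them, $M_{s+\epsilon}\cap M_{s-\epsilon}$ corresponds to the locus of locally free sheaves.
\end{prop}

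\begin{proof}
Let $E$ be $s$-semistable, and put $G=\Phi^{-1}E$. If $\Hom(E,P_y)$ or $\Hom(P_y,E)$ is nonzero, then $P_y$ is one of the factors in \eqref{eq:poly}. This happens for only finitely many $y$.

If $E\in M_{s+\epsilon}$, then $\Hom(E,P_y)=0$ for all $y$. By \eqref{eq:fibers}, $G$ is a complex of vector bundles in degrees $-1,0$, whose differential is injective on fibers outside a finite set. So $G$ is a torsion-free sheaf. If $E\in M_{s-\epsilon}$, then $\Hom(P_y,E)=0$ for all $y$. Now $G$ is a complex of vector bundles in degrees $0,1$, whose differential is surjective outside a finite set. So $G^\vee$ is a torsion-free sheaf. In both cases the sheaf is generically stable.

Conversely, let $I$ be a torsion-free, generically stable sheaf on $Y$ with the rank and fiber degree of $w$. By Lemma \ref{lem:WIT}, $\Phi^{-1}\OO_x$ is a torsion sheaf. Hence
\[
\Hom(\Phi I,\OO_x[i])=\Ext^i(I,\Phi^{-1}\OO_x)
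\]
vanishes unless $i=0,1$, and $\Phi I$ is a complex of vector bundles in degrees $-1,0$. On a general fiber it is a shift of a stable bundle, and the shift is zero because $r>0$. So its differential is injective, and $\Phi I$ is a generically stable sheaf. For a stable fiber sheaf $F$, Lemma \ref{lem:WIT} gives
\[
\Hom(F,\Phi I)=0\ \text{ if }\mu(F)>s,\qquad \Hom(\Phi I,F)=0\ \text{ if }\mu(F)\leq s.
\]
If $I$ has class $w$, this says that $\Phi I\in M_{s+\epsilon}$.

Now let $I\in M_Y(w^\vee)$. The complex $I^\vee$ has cohomology $I^*$ in degree $0$, and zero-dimensional cohomology in degree $1$. So $\Phi(I^\vee)$ is obtained from the sheaf $\Phi(I^*)$ by extensions with sheaves $P_y$. By the previous paragraph applied to $I^*$, it is an $s$-semistable sheaf. It lies in $M_{s-\epsilon}$, because for every stable fiber sheaf $F$ of slope $s$ we have $\Hom(F,\Phi(I^\vee))=0$. Indeed, such an $F$ must be some $P_y$: otherwise \eqref{eq:fibers} and $\chi(F,P_y)=0$ would give $\Phi^{-1}F=0$. And
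\[
\Hom(P_y,\Phi(I^\vee))=\Hom(\OO_y[-1],I^\vee)=\Hom(I,\OO_y[-1])=0.
\]

Integral transforms and derived duals commute with base change, and a family of complexes whose fibers are sheaves is a flat family of sheaves. So these bijections are isomorphisms of moduli spaces. The last assertion holds because $G$ and $G^\vee$ are both sheaves exactly when $G$ is locally free.
\end{proof}

\begin{rem}
Proposition \ref{prop:FM} is a version of the comparison results of \cite{Br98,Yo24}. The device of following the relative transform by the derived dual is used by Bernardara--Hein \cite{BH} and by Lo--Martinez \cite[Section 5]{LM}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Choose $a>0$ and $b$ with $ad-br=1$. By Section \ref{para:FM}, $Y=J_X(a,b)$ is the surface that appears in Bridgeland's theorem. The class $w$ has rank one, so $M_Y(w)$ is a nonempty disjoint union of copies of $\Pic^0(Y)\times Y^{[n]}$. Theorem \ref{thm:wallcross} and Proposition \ref{prop:FM} give
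\[
D^b(M_X(v))\simeq D^b(M_{s+\epsilon})\simeq D^b(M_Y(w)).
\]
The derived category of a connected variety is not a nontrivial direct sum, so this equivalence matches the connected components of the two sides. If $h^1(\OO_X)=0$, then $\Pic^0(Y)$ is a point, and $D^b(Y^{[n]})\simeq D^b(X^{[n]})$ by \cite{Pl}.
\end{proof}

\begin{cor}\label{cor:rational}
If $X$ is a rational elliptic surface, possibly with a multiple fiber, then $M_X(v)$ has a full exceptional collection.
\end{cor}

\begin{proof}
The surface $X$ has one, being an iterated blow-up of $\PP^2$. Hence so does $X^{[n]}$, by \cite{KS}.
\end{proof}

\section{Minimal models of the Hilbert scheme}\label{sec:models}

In the last two sections, $X$ and $n$ are as in Theorem \ref{thm:main2}, and $W=X^{[n]}$. The surface $X$ is simply connected. Since it has a section, each $J_X(a,b)$ is isomorphic to $X$ over $\PP^1$. Let $h\colon W\to\operatorname{Sym}^n\PP^1=\PP^n$ be the natural map. Then
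\[
\omega_X=\pi^*\OO(k),\qquad \omega_W=h^*\OO(k),\qquad k=\chi(\OO_X)-2>0.
\]

By a \emph{model} we mean a smooth projective variety $Z$ with $K_Z$ nef, together with a birational map to $W$. This map is an isomorphism in codimension one, and the two canonical classes agree on a common resolution. So $h$ induces a morphism $Z\to\PP^n$. The curves that it contracts are those of canonical degree zero, and we call them \emph{vertical}. By the negativity lemma, strict transform identifies $N^1(Z/\PP^n)$ with
\[
\mathsf{N}:=N^1(W/\PP^n).
\]
By \cite{Fog}, $\Pic(W)=\Pic(X)\oplus\mathbb{Z}$. As $\pi$ has integral fibers, the divisors of fiber degree zero on $X$ give the zero class in $\mathsf{N}$. Thus $\dim\mathsf{N}\leq2$.

Choose an ample divisor $H$ with $H\cdot f=1$, and let $v$ be the class of $I(H)$, where $I$ is an ideal sheaf of colength $n$. The walls are the numbers $1-q/p$ with $p\geq1$ and $1\leq q\leq n$. Let
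\[
\frac01=\frac{p_0}{q_0}<\frac{p_1}{q_1}<\dots<\frac{p_m}{q_m}=\frac12
\]
be the reduced fractions in $[0,\frac12]$ with denominator at most $n$. Put $s_0=-\infty$, and $s_j=1-q_j/p_j$ for $j\geq1$. Let $u_j\in\Kn(X)$ be the class of rank zero with $c_1=p_jf$ and $\chi=p_j-q_j$. In particular $u_0=-[\OO_x]$.

For $1\leq j\leq m$, let $W_j=M_s$, where $s_{j-1}<s<s_j$. Then $W_1=W$. Proposition \ref{prop:FM}, applied to $(a,b)=(p_j,p_j-q_j)$, gives classes $w_j$ of rank $q_j$ with
\begin{equation}\label{eq:two}
W_j\cong M_X(w_j^\vee)\quad(1\leq j\leq m),\qquad W_{j+1}\cong M_X(w_j)\quad(0\leq j<m),
\end{equation}
where we set $w_0=v$. So $W_j$ carries two contractions as in Section \ref{para:Uhl}, of ranks $q_{j-1}$ and $q_j$. We denote them by $\gamma_j^-$ and $\gamma_j^+$. Both contract Hecke lines: for $q_j\geq 2$, the spaces $M_X(w_j+[\OO_x])$ and $M_X(w_j^\vee+[\OO_x])$ are nonempty by Theorem \ref{thm:main1}, because $q_j\leq n$.

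\begin{lem}\label{lem:models}
Each $W_j$ is a model. The curves contracted by $\gamma_j^\pm$ are vertical.
\end{lem}

\begin{proof}
By Theorem \ref{thm:wallcross}, the smooth projective variety $W_j$ is derived equivalent to $W$. So it is connected, and its canonical class is nef \cite{Kaw}. By Proposition \ref{prop:FM}, $W_j$ and $W_{j+1}$ share a dense open subset. Hence each $W_j$ is a model.

The second statement is clear for the Hilbert--Chow morphism. In higher rank, let $\Ec$ be the family of sheaves over a smooth curve $T$ that maps into a fiber of $\gamma$. Its members agree with one vector bundle outside a finite set. So we can choose $D\in|K_X|$, a sum of smooth fibers, on whose components they all restrict to stable bundles. The trace-free endomorphisms of a stable bundle on an elliptic curve have no cohomology. Therefore the equation of $D$ induces an isomorphism of complexes on $T$,
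\[
R\Hom_X(\Ec,\Ec)_0\cong R\Hom_X(\Ec,\Ec\otimes\omega_X)_0.
\]
By Serre duality, the pull-back to $T$ of the tangent bundle of the moduli space is self-dual. So it has degree zero.
\end{proof}

\begin{lem}\label{lem:cones}
The space $\mathsf{N}^*$ can be identified with the plane in $\Kn(X)_{\mathbb{R}}$ spanned by the fiber sheaves, in such a way that the Hecke lines of $\gamma_j^-$ and $\gamma_j^+$ have classes $u_{j-1}$ and $-u_j$. These two classes generate the closed cone of vertical curves of $W_j$.
\end{lem}

\begin{proof}
A class $\xi$ with $\chi(\xi,v)=0$ defines a line bundle $\lambda(\xi)$ on each $W_j$, with fiber $\det R\Hom(\xi,E)$ at $E$. These line bundles agree on the common open subsets. If $\Ec$ is a family over a smooth curve $T$, then
\[
\deg\lambda(\xi)|_T=\chi(\xi,\kappa(\Ec)),\qquad \kappa(\Ec):=[R\mathrm{pr}_{X*}\Ec].
\]
So $\kappa$ induces a linear map $\mathsf{N}^*\to\Kn(X)_{\mathbb{R}}/\mathbb{R}v$, which is independent of $j$.

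The transform at the wall $s_j$ sends $[\OO_y]$ to $-u_j$. By \eqref{eq:A3}, the two kinds of Hecke lines on $W_j$ therefore have $\kappa\equiv u_{j-1}$ and $\kappa\equiv-u_j$ modulo $v$. These classes are independent, and $\dim\mathsf{N}\leq2$. This gives the identification.

The pull-back of an ample class by $\gamma_j^\pm$ is nef and vanishes on the corresponding Hecke lines. It is nonzero in $\mathsf{N}$, because $\gamma_j^\pm$ is birational onto its image. So both classes are extremal.
\end{proof}

\begin{prop}\label{prop:models}
Every model is isomorphic to exactly one of the varieties $W_1,\dots,W_m$.
\end{prop}

\begin{proof}
Let $Z$ be a model. Choose a very ample divisor on $Z$ whose class $A\in\mathsf{N}$ satisfies $A\cdot u_j\neq0$ for all $j$. Its strict transforms on the $W_j$ move without fixed components.

Since $q_0=1$ and $q_m=2$, the Hecke lines of $\gamma_1^-$ and those of $\gamma_m^+$ sweep out divisors. Therefore $A\cdot u_0>0>A\cdot u_m$. So there is a $j$ with
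\[
A\cdot u_{j-1}>0>A\cdot u_j.
\]
By Lemma \ref{lem:cones}, $A$ is ample on $W_j$ relative to $\PP^n$. Thus $Z$ and $W_j$ are the relative Proj of the same graded algebra, and $Z\cong W_j$.

Now suppose that $W_i\cong W_j$ with $i<j$. An isomorphism preserves vertical curves, and so it matches the two extremal rays. In rank $q$, the curves in the ray cover a locus of codimension $\max(q-1,1)$. Hence the unordered pairs $\{q_{i-1},q_i\}$ and $\{q_{j-1},q_j\}$ become equal when $1$ is identified with $2$.

The pairs themselves are distinct, by Appendix \ref{app}. The denominators $1$ and $2$ occur only as $q_0$ and $q_m$. So $i=1$, $j=m$, and $q_{m-1}=q_1=n$. Then $n$ is odd, and the Hilbert--Chow morphism is matched with $\gamma_m^+$. The former has fibers of dimension $n-1$. The fibers of the latter have dimension at most $2\lfloor n/2\rfloor-1=n-2$. This is a contradiction.
\end{proof}

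\begin{rem}
In particular $M_X(w_j)\not\cong X^{[n]}$ for $0<j<m$. So the equivalence in Theorem \ref{thm:main1} cannot in general be replaced by an isomorphism. For K3 surfaces, the description of all minimal models by wall-crossing is due to Bayer and Macr\`i \cite{BaM}.
\end{rem}

\section{Fourier--Mukai partners of the Hilbert scheme}\label{sec:partners}

\begin{prop}\label{prop:birational}
Let $Z$ be a smooth projective variety, and let $\Psi\colon D^b(Z)\to D^b(W)$ be an equivalence. Then $Z$ is birational to $W$.
\end{prop}

\begin{proof}
The canonical system of $W$ is free. By Toda's theorem on pluricanonical divisors \cite[Theorem 1.1]{To06}, there is a morphism $g\colon Z\to\PP^n$ with connected fibers such that, for general $\sigma\in\PP^n$, the functor $\Psi$ restricts to an equivalence $D^b(Z_\sigma)\simeq D^b(W_\sigma)$ commuting with push-forward. For $\sigma=c_1+\dots+c_n$, the fiber
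\[
W_\sigma=X_{c_1}\times\dots\times X_{c_n}
\]
is an abelian variety. Hence so is $Z_\sigma$ \cite{HNW}.

An equivalence between abelian varieties sends a skyscraper sheaf to a shift of a simple semihomogeneous bundle on a translate of an abelian subvariety \cite{Orl,dJO}. So, for general $z\in Z$, the object $\Psi(\OO_z)$ is a shift of the push-forward of such a sheaf $G_z$ on $W_{g(z)}$. Over a dense open set $Z^\circ\subset Z$, the kernel of $\Psi$ is then a shift of a sheaf on $Z^\circ\times_{\PP^n}W$, flat over $Z^\circ$, with fibers $G_z$.

Let $B\subset\PP^n$ be the set of reduced divisors that avoid the critical values of $\pi$. We may assume that $g(Z^\circ)\subset B$. The general fiber of $g$ is irreducible, so $\pi_1(Z^\circ)\to\pi_1(B)$ is surjective. It follows that
\[
\ch(G_z)\in H^*(W_\sigma,\QQ)=\bigotimes_{i=1}^nH^*(X_{c_i},\QQ),\qquad \sigma=g(z),
\]
is invariant under the monodromy of $h$.

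Moving one point $c_i$ realizes the monodromy of $\pi$ on the $i$-th factor, and acts trivially on the others. The monodromy of $\pi$ has no invariants in $H^1$ of a fiber, because $H^1(X,\QQ)=0$. We can also permute the points $c_i$. Therefore every invariant class is a polynomial in the ample class
\[
\vartheta=\sum_i\mathrm{pr}_i^*[\mathrm{pt}].
\]
The lowest nonzero component of $\ch(G_z)$ is a positive multiple of the class of its support. The class of an abelian subvariety $S$ with $0\neq S\neq W_\sigma$ is not proportional to a power of $\vartheta$. Indeed, it is annihilated by the pull-back of an ample divisor on $W_\sigma/S$, and this pull-back has positive product with $\vartheta^{n-1}$. So $G_z$ is a skyscraper sheaf, or a semihomogeneous bundle on all of $W_\sigma$.

In the second case, Mukai's formula \cite{Muk} shows that $\ch(G_z)$ is proportional to
\[
\exp\Big(\frac ba\vartheta\Big)=a^{-n}\prod_i\mathrm{pr}_i^*\big(a+b[\mathrm{pt}]\big)
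\]
for some coprime integers $a>0$ and $b$. Since $J_X(a,b)\cong X$, there is a relative autoequivalence $\Theta$ of $D^b(X)$ that sends the class $a+b[\mathrm{pt}]$ on each smooth fiber to $\pm[\mathrm{pt}]$. Let $\Theta^{[n]}$ be the autoequivalence of $D^b(W)$ that corresponds to $\Theta^{\boxtimes n}$ under the McKay equivalence \cite{BKR,Hai,Pl}.

Away from the diagonals, the McKay equivalence is descent along a free action of the symmetric group. So $\Theta^{[n]}$ acts on objects pushed forward from $W_\sigma$ as the exterior product of the restrictions of $\Theta$ to the fibers $X_{c_i}$. After replacing $\Psi$ by $\Theta^{[n]}\circ\Psi$, the class $\ch(G_z)$ is a multiple of the class of a point, and we are in the first case.

Thus we may assume that $\Psi$ sends some skyscraper sheaf to a shift of a skyscraper sheaf. Then $Z$ is birational to $W$ by \cite[Corollary 6.14]{Huy}.
\end{proof}

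\begin{proof}[Proof of Theorem \ref{thm:main2}]
Nefness of the canonical class is a derived invariant \cite{Kaw}, so (i) implies (ii) by Proposition \ref{prop:birational}. Proposition \ref{prop:models} and \eqref{eq:two} show that (ii) implies (iii), and Theorem \ref{thm:main1} shows that (iii) implies (i). By Proposition \ref{prop:models}, the number of isomorphism classes is $m$, which is computed in Appendix \ref{app}.
\end{proof}

\appendix
\section{Computations}\label{app}

Let $F$ be a fiber sheaf, and let $v$ be any class. We have $K_X\cdot c_1(F)=0$, so $\chi(F)=\ch_2(F)$. Riemann--Roch gives
\begin{equation}\label{eq:A1}
\chi(v,F)=\chi(F,v)=r(v)\chi(F)-c_1(v)\cdot c_1(F).
\end{equation}
In particular $\chi(F,F)=-c_1(F)^2$, which is nonnegative by Zariski's lemma. Expanding $\chi(v-[F],v-[F])$, we obtain
\begin{equation}\label{eq:A2}
n(v-[F])=n(v)+\chi(v,F)+\tfrac12c_1(F)^2.
\end{equation}

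A Hecke line of sheaves of class $w$ is given by an exact sequence on $X\times\PP^1$,
\[
0\longrightarrow\Ec\longrightarrow V\boxtimes\OO\longrightarrow\OO_x\boxtimes\OO(1)\longrightarrow0,\qquad [V]=w+[\OO_x].
\]
Push this sequence and its derived dual forward to $X$. Since $\chi(\OO_{\PP^1}(1))=2$, $\chi(\OO_{\PP^1}(-1))=0$ and $[\OO_x^\vee]=[\OO_x]$, we get
\begin{equation}\label{eq:A3}
\kappa(\Ec)=w-[\OO_x],\qquad \kappa(\Ec^\vee)=w^\vee+[\OO_x].
\end{equation}

Finally, the Farey fractions of order $n\geq2$ divide $[0,1]$ into $\sum_{q\leq n}\varphi(q)$ intervals, placed symmetrically about $\frac12$. Hence
\[
m=\frac12\sum_{q=1}^n\varphi(q).
\]
Consecutive fractions satisfy $p_jq_{j-1}-p_{j-1}q_j=1$. So the ordered pair $(q_{j-1},q_j)$ determines $p_j$ modulo $q_j$, and hence determines the interval. The reversed pair belongs to the mirror interval in $[\frac12,1]$. It follows that the unordered pairs $\{q_{j-1},q_j\}$, for $1\leq j\leq m$, are distinct.

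\begin{thebibliography}{MSYZ}

\bibitem[AHR]{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020).

\bibitem[AHH]{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).

\bibitem[BaM]{BaM} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. \textbf{198} (2014).

\bibitem[BH]{BH} M. Bernardara and G. Hein, \emph{The Euclid--Fourier--Mukai algorithm for elliptic surfaces}, Asian J. Math. \textbf{18} (2014).

\bibitem[BO]{BO} A. Bondal and D. Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem[Br98]{Br98} T. Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. \textbf{498} (1998).

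\bibitem[Br02]{Br02} T. Bridgeland, \emph{Flops and derived categories}, Invent. Math. \textbf{147} (2002).

\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[BM01]{BM01} T. Bridgeland and A. Maciocia, \emph{Complex surfaces with equivalent derived categories}, Math. Z. \textbf{236} (2001).

\bibitem[BM02]{BM02} T. Bridgeland and A. Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[dJO]{dJO} A. J. de Jong and M. Olsson, \emph{Point objects on abelian varieties}, preprint, 2022.

\bibitem[EL]{EL} G. Ellingsrud and M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. \textbf{37} (1999).

\bibitem[Fog]{Fog} J. Fogarty, \emph{Algebraic families on an algebraic surface, II}, Amer. J. Math. \textbf{95} (1973).

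\bibitem[Fr]{Fr} R. Friedman, \emph{Vector bundles and $SO(3)$-invariants for elliptic surfaces}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Hai]{Hai} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the D-equivalence conjecture}, arXiv:2010.01127.

\bibitem[HLS]{HLS} D. Halpern-Leistner and S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[HuL]{HuL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[HNW]{HNW} D. Huybrechts and M. Nieper-Wisskirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. \textbf{267} (2011).

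\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{D-equivalence and K-equivalence}, J. Differential Geom. \textbf{61} (2002).

\bibitem[KS]{KS} A. Krug and P. Sosna, \emph{On the derived category of the Hilbert scheme of points on an Enriques surface}, Selecta Math. \textbf{21} (2015).

\bibitem[LM]{LM} J. Lo and C. Martinez, \emph{Geometric stability conditions under autoequivalences and applications: elliptic surfaces}, arXiv preprint, 2022.

\bibitem[MSYZ]{MSYZ} D. Maulik, J. Shen, Q. Yin and R. Zhang, \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, Invent. Math. (2025).

\bibitem[Muk]{Muk} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. \textbf{18} (1978).

\bibitem[Orl]{Orl} D. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002).

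\bibitem[Pl]{Pl} D. Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. \textbf{216} (2007).

\bibitem[STV]{STV} T. Sch\"urg, B. To\"en and G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem[SV]{SVdB} \v S. \v Spenko and M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. \textbf{210} (2017).

\bibitem[To06]{To06} Y. Toda, \emph{Fourier--Mukai transforms and canonical divisors}, Compos. Math. \textbf{142} (2006).

\bibitem[To24]{To24} Y. Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. \textbf{2350}, Springer, 2024.

\bibitem[Yo99]{Yo99} K. Yoshioka, \emph{Some notes on the moduli of stable sheaves on elliptic surfaces}, Nagoya Math. J. \textbf{154} (1999).

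\bibitem[Yo24]{Yo24} K. Yoshioka, \emph{Wall crossing for moduli of stable sheaves on an elliptic surface}, Math. Z. \textbf{306} (2024).

\end{thebibliography}

\end{document}
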